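\documentclass[12pt,a4paper,reqno]{amsart}

\usepackage{a4wide}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\R{\mathbb R}
\def\H{\mathcal H}
\def\K{\mathcal K}
\def\I{\mathbf 1}
\newcommand{\qand}{\quad\text{and}\quad}
\numberwithin{equation}{section}

\begin{document}

\title[Differentiability of SRB entropy for billiards]{Differentiability of SRB entropy for dispersing billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the SRB entropy of a dispersing billiard with finite horizon, in any dimension, is a $C^1$ function of the table. In the plane its derivative is Lipschitz, but a second derivative need not exist. The proofs rest on an exponentially convergent expansion of the entropy over finite orbit segments. For semi-dispersing billiards, gases of hard balls among them, the entropy is H\"older continuous with an absolute exponent.
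\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

An \emph{SRB measure} is an invariant probability measure with a positive Lyapunov exponent whose conditional measures on unstable manifolds are absolutely continuous. Its entropy, the \emph{SRB entropy}, is the average sum of the positive exponents, and so measures how fast typical orbits separate. We are interested in how this number responds to a change of the system.

For uniformly hyperbolic attractors, which are structurally stable, the response is smooth \cite{Co,Ru}. Differentiability is also known for conservative diffeomorphisms with a sufficiently regular dominated splitting \cite{SVV}. Away from these settings the general results are mostly qualitative. Alves and Viana \cite{AV} studied the continuity of SRB measures, or \emph{statistical stability}, and Alves, Oliveira and Tahzibi \cite{AOT} the continuity of their entropy for endomorphisms. Alves, Carvalho and Freitas \cite{ACF} obtained both properties for diffeomorphisms whose Gibbs-Markov structures can be matched, and applied this to H\'enon maps. Going beyond continuity is delicate: the SRB measure is differentiable in some families with bifurcations \cite{BG} and not in others \cite{Ba,BBS}.

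Besides H\'enon maps, the main systems that Young \cite{Yo} modelled with such structures are the dispersing billiards of Sinai \cite{Si70}. Their SRB measure is explicit, so statistical stability is immediate and the whole difficulty lies in the entropy. The unstable direction jumps across a dense family of hypersurfaces, which move and recombine as the table is deformed. Continuity of the entropy can be read from Sinai's formula; see \cite{Ch00} for a survey. The closest quantitative results concern other quantities and rely on exponential mixing in the plane. Chernov and Dolgopyat \cite{CD} proved that the diffusion matrix is log-Lipschitz in the position of a scatterer. Demers and Zhang \cite{DZ} obtained H\"older dependence of spectral data, and Canestrari \cite{Ca} linear response to the opening of a small hole. The Lyapunov exponent is known to be differentiable for open billiards without eclipses \cite{AS}, which have no grazing collisions. We know of no earlier proof that the entropy of a Sinai billiard is differentiable, or even Lipschitz.

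In this work we prove that it is $C^1$ in every dimension, and we find its exact regularity in the plane. No Gibbs-Markov structures are matched and no mixing is used. This matters in dimension three or more, where the exponential mixing theorem of \cite{BT} is conditional on a complexity hypothesis. Instead, we write the entropy as a series whose $N$th term is an integral over orbit segments with $N$ flights. To differentiate a term we move each segment with its two ends held fixed. In these coordinates grazing collisions cease to be singular, and boundary terms come only from flights that just miss a scatterer.

Boundary terms carried by the singular set already appear in \cite{CD}. The link between Jacobi fields and the Hessian of the action is classical \cite{MM}, and the genericity argument of Section~\ref{sec:sharp} is in the spirit of \cite{PS}.

\subsection{Billiard tables}
A \emph{table} $Q$ is what remains of a flat torus of dimension $d\ge2$ after removing finitely many open sets, each bounded by a compact $C^\infty$ hypersurface called a \emph{wall}. The closures of the connected components of the lifts of these sets to $\R^d$ are the \emph{scatterers}. We consider the following properties.

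\begin{enumerate}
\item[(\textbf{P}$_0$)] \emph{Semi-dispersing}: the scatterers are convex, distinct walls meet transversally, and $Q$ has positive volume.
\item[(\textbf{P}$_1$)] \emph{Dispersing}: the scatterers are compact, convex and pairwise disjoint, and their second fundamental forms are positive definite.
\item[(\textbf{P}$_2$)] \emph{Finite horizon}: every straight line meets the interior of a scatterer.
\end{enumerate}
Note that (\textbf{P}$_1$) implies (\textbf{P}$_0$).

A particle moves in $Q$ with unit speed and is reflected elastically at $\partial Q$. A \emph{collision} is a pair $(x,v)$ with $x\in\partial Q$, $|v|=1$ and $c=\langle v,n\rangle\ge0$, where $n$ is the unit normal pointing into $Q$. The collision map $T$ preserves the measure $d\mu=c\,dx\,dv$, and the flow preserves the Liouville measure. Let $h(T)$ and $h(\mathrm{flow})$ be their entropies with respect to the normalized measures. By Abramov's formula we may define
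\begin{equation}\label{eq:H}
\H=\|\mu\|\,h(T)=|S^{d-1}|\,|Q|\,h(\mathrm{flow}),
\end{equation}
where the total mass $\|\mu\|$ is a constant multiple of $|\partial Q|$.

\subsection{Smooth families}
A family $(Q_a)$, with $a$ in an open subset of a Euclidean space, is \emph{smooth} if each wall is the image of a fixed manifold under an embedding that is $C^\infty$ jointly with $a$. Under (\textbf{P}$_1$) we parametrize the boundary of each scatterer by its normal, $n\mapsto X_a(n)$. Then $\varrho=DX_a(n)$ is the inverse of the second fundamental form, and the factors in \eqref{eq:H} are smooth and positive functions of $a$.

All our statements are local, so we keep $a$ in a small closed ball. The constants $C>0$ and $0<\theta<1$ depend only on the family and may increase from line to line. In particular, powers of $N$ that multiply $\theta^N$ are absorbed without comment.

\subsection{Statement of results}

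\begin{maintheorem}\label{th:A}
Let $(Q_a)$ be a smooth family satisfying \textup{(\textbf{P}$_1$)}. If $d=2$, or if \textup{(\textbf{P}$_2$)} holds, then $h(T)$ and $h(\mathrm{flow})$ are $C^1$ functions of $a$.
\end{maintheorem}

The derivative is given by an exponentially convergent series; see \eqref{eq:series} and \eqref{eq:derivative}.

\begin{maintheorem}\label{th:B}
Let $d=2$.
\begin{enumerate}
\item In every smooth family satisfying \textup{(\textbf{P}$_1$)} and \textup{(\textbf{P}$_2$)}, both entropies have locally Lipschitz derivatives.
\item There is such a family, with one parameter, in which neither entropy is twice differentiable at $a=0$.
\end{enumerate}
\end{maintheorem}

The second derivative jumps when three scatterers acquire a common tangent. If hyperbolicity is dropped altogether, a modulus of continuity survives.

\begin{maintheorem}\label{th:C}
There is an absolute constant $\gamma>0$ such that $h(\mathrm{flow})$ is locally $\gamma$-H\"older in every smooth family satisfying \textup{(\textbf{P}$_0$)}, in any dimension.
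\end{maintheorem}

\begin{maincorollary}
The entropy of the planar Lorentz gas with one disc of radius $r$ per unit square is $C^1$ in $r\in(0,1/2)$. The entropy of any number of identical hard balls of radius $r<1/4$ in a unit torus, with fixed energy and zero total momentum, is locally $\gamma$-H\"older in $r$, as long as the configuration space has positive volume.
\end{maincorollary}

The first assertion is a case of Theorem~\ref{th:A}. For the second, the walls are the cylinders $|q_i-q_j|=2r$ in the torus of configurations modulo translations. They bound convex sets, and the normals of two of them are never parallel because they involve different pairs of balls. So Theorem~\ref{th:C} applies.

We do not determine the optimal regularity for $d\ge3$, for infinite horizon or for hard balls.

\section{Jacobi fields and entropy formula}\label{sec:formula}

In this section the table is fixed. We recall Sinai's formula and turn it into a series with exponentially small terms.

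\subsection{Orbit segments}
Assume (\textbf{P}$_0$). An \emph{$N$-segment} is a sequence of consecutive collisions $(x_k,v_k)$, $0\le k\le N$, lifted to $\R^d$. We write $n_k,c_k,\varrho_k$ for the data of the $k$th collision, and $\tau_k=|x_{k+1}-x_k|$. The segment is \emph{regular} if all $c_k>0$, each $x_k$ lies on only one scatterer, and the flights touch scatterers only at their ends. Since $\mu$ is invariant, it defines a measure on segments, which may be computed at any one of the collisions.

Let $R(n)$ be the reflection in $n^\perp$, and identify $v_{k-1}^\perp$ with $v_k^\perp$ through $R(n_k)$. Let $\pi_k\colon n_k^\perp\to v_k^\perp$ be the orthogonal projection, so that $|\det\pi_k|=c_k$. The transversal displacement $w(t)$ of a variation of the orbit is a \emph{Jacobi field}. It is affine along flights, and at the $k$th collision its slope increases by $\K_kw$, where
\[
\K_k=2c_k(\pi_k^{-1})^*K_k\pi_k^{-1}\ge0
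\]
and $K_k$ is the second fundamental form. Let $J(s,t)$ be the matrix that gives $w(t)$ from the initial slope when $w(s)=0$. We write $J_{jk}$ if $s,t$ are the times of collisions $j,k$. Then $J_{0,k+1}=(I+\tau_kB_k)J_{0k}$, where
\begin{equation}\label{eq:B}
B_1=\tau_0^{-1}I+\K_1\qand B_{k+1}=B_k(I+\tau_kB_k)^{-1}+\K_{k+1}
\end{equation}
are the curvatures of the wave front issued from $x_0$. They are positive definite, so $J(s,t)$ is invertible for $s<t$. Hence $(x_0,x_N)$ are local coordinates on regular segments, and
\begin{equation}\label{eq:density}
d\mu=\frac{c_0c_N}{\det J_{0N}}\,dx_0\,dx_N .
\end{equation}

Consider the block tridiagonal operator
\[
(Lw)_k=\K_kw_k+\frac{w_k-w_{k-1}}{\tau_{k-1}}+\frac{w_k-w_{k+1}}{\tau_k},\qquad 0<k<N,\quad w_0=w_N=0 .
\]
By \eqref{eq:B}, its pivots in Gaussian elimination are $B_k+\tau_k^{-1}I$. Therefore
\begin{equation}\label{eq:detJ}
\det J_{0N}=\det L\,\prod_{k=0}^{N-1}\tau_k^{d-1}.
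\end{equation}

As the source of the front recedes into the past, its curvature at a given collision decreases to a limit $B$. \emph{Sinai's formula} states that for semi-dispersing billiards
\[
\H=\int\log\det(I+\tau B)\,d\mu ;
\]
see \cite{Si70,Si79,KS,Ch91}. Setting $\H_N=\int\log\det J_{0N}\,d\mu$, dominated convergence gives
\begin{equation}\label{eq:sinai}
\H=\lim_{N\to\infty}(\H_{N+1}-\H_N).
\end{equation}

\subsection{The linearized reflection law}
From here until the end of Section~\ref{sec:sharp} we assume the hypotheses of Theorem~\ref{th:A}. In particular the distances between scatterers are bounded below.

The operator $L$ blows up at grazing collisions. We remove this singularity by using the normals as unknowns. Given a sequence of scatterers, the normals $n_0,\dots,n_N$ determine a polygon, and the reflection law reads $\Phi=0$, where
\[
\Phi_k=\tfrac12\big(R(n_k)v_{k-1}-v_k\big),\qquad 0<k<N,
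\]
is projected to $v_k^\perp$. We use orthonormal frames of $n_k^\perp$ and $v_k^\perp$, chosen smoothly near the segment under study. Then $\Phi_k$ is a function of $(n_{k-1},n_k,n_{k+1},a)$ with uniformly bounded derivatives of each order, however small $c_k$ is. Let $M$ be the Jacobian matrix of $\Phi$ with respect to $(n_1,\dots,n_{N-1})$.

On an orbit, a variation $\xi_k$ of $n_k$ gives the displacement $w_k=\pi_k\varrho_k\xi_k$. Its effect on the reflection $R(n_k)$ adds $2A_k\xi_k$ to the outgoing direction, where
\[
A_k\xi=c_k\xi-\langle v_k,\xi\rangle n_k=c_k(\pi_k^{-1})^*\xi .
\]
As $2A_k\xi_k=\K_kw_k$, we obtain
\begin{equation}\label{eq:M}
M\xi=\tfrac12Lw .
\end{equation}

\begin{lemma}\label{lem:green}
On every regular segment, the blocks of $G=M^{-1}$ satisfy $\|G_{jk}\|\le C\theta^{|j-k|}$.
\end{lemma}

\begin{proof}
We first show that
\[
\langle Lw,w\rangle=\sum_k\frac{|w_{k+1}-w_k|^2}{\tau_k}+\sum_k\langle\K_kw_k,w_k\rangle\ge C^{-1}\sum_k|w_k|^2 .
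\]
If $d=2$ this is clear, since $\K_k=2/(c_k\varrho_k)$. If (\textbf{P}$_2$) holds, the flights are bounded and $\K_k\ge C^{-1}c_k$. Moreover, there is $N_0$ such that among any $N_0$ consecutive collisions one has $c_k\ge1/N_0$ (enlarge $N_0$ to serve both purposes). Otherwise, as $|v_k-v_{k-1}|=2c_k$, we would find arbitrarily long pieces of orbit with arbitrarily small deflections, and in the limit a line contradicting (\textbf{P}$_2$). Thus each index is within a bounded distance of an end or of an index where $\K_k\ge C^{-1}$, and the inequality follows.

Hence $\|w\|\le C\|M\xi\|$ in $\ell^2$. The formula for $L$ then bounds the sequence $A_k\xi_k=\frac12\K_kw_k$ in the same way. Finally
\[
|\xi|\le C\big(|A_k\xi|+|\pi_k\varrho_k\xi|\big)\quad\text{for }\xi\in n_k^\perp .
\]
By compactness it suffices to check that the right side vanishes only for $\xi=0$, including when $c_k=0$. For $c_k>0$ the map $\pi_k$ is invertible. For $c_k=0$, vanishing means that $\xi\perp v_k$ and $\varrho_k\xi$ is parallel to $v_k$, so that $\langle\varrho_k\xi,\xi\rangle=0$.

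So both $M$ and $M^{-1}$ are bounded in $\ell^2$. Since $M$ is banded, the Neumann series for $(MM^*)^{-1}$ gives the exponential decay of $M^{-1}=M^*(MM^*)^{-1}$, as in \cite{DMS}.
\end{proof}

\subsection{Entropy formula}
Let $m_{ij}$ be the modulus of the principal minor of $M$ with block indices $i,\dots,j$, and let $m_{ij}=1$ if $i>j$. This minor is the determinant attached to the segment from $x_{i-1}$ to $x_{j+1}$. Define a function $F_N$ on $N$-segments by
\[
F_1=(d-1)\log\tau_0,\qquad F_2=\log m_{11},\qquad
F_N=\log\frac{m_{1,N-1}\,m_{2,N-2}}{m_{1,N-2}\,m_{2,N-1}}\quad(N\ge3).
\]
Set $b_k=2^{1-d}c_k\det\varrho_k$. By \eqref{eq:detJ}, \eqref{eq:M} and telescoping,
\begin{equation}\label{eq:telescope}
\log\Big(\det J_{0N}\prod_{k=1}^{N-1}b_k\Big)=\log\Big(m_{1,N-1}\prod_{k=0}^{N-1}\tau_k^{d-1}\Big)=\sum_{0\le i<j\le N}F_{j-i}(x_i,\dots,x_j).
\end{equation}

\begin{proposition}\label{prop:series}
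We have $|F_N|\le C\theta^N$ for $N\ge2$, and
\begin{equation}\label{eq:series}
\H=-\int\log b\,d\mu+\sum_{N\ge1}I_N,\qquad\text{where }I_N=\int F_N\,d\mu .
\end{equation}
The first integral is a $C^\infty$ function of $a$.
\end{proposition}

\begin{proof}
Let $N\ge3$ and $r=N-1$. Jacobi's identity for the minors of an inverse matrix gives
\begin{equation}\label{eq:jacobi}
F_N=\log\big|\det\big(I-G_{11}^{-1}G_{1r}G_{rr}^{-1}G_{r1}\big)\big| .
\end{equation}
The matrices $G_{11}^{-1}$ and $G_{rr}^{-1}$ are Schur complements in $M$, so they are bounded by Lemma~\ref{lem:green} applied to shorter segments. The bound on $F_N$ follows for large $N$. For bounded $N$ it holds because the minors are bounded above and below.

Integrating \eqref{eq:telescope} and using \eqref{eq:sinai} we get \eqref{eq:series}. In the first integral, the integration in $v$ leaves a linear combination of $\int dx$ and $\int\log\det\varrho\,dx$.
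\end{proof}

\section{Differentiability of the entropy}\label{sec:C1}

By Proposition~\ref{prop:series}, Theorem~\ref{th:A} follows once we show that each $I_N$ is $C^1$ with derivative $O(\theta^N)$. We differentiate along an arbitrary unit direction in parameter space, and denote this derivative by a prime.

\subsection{Moving segments with fixed ends}
Let $D$ be the derivative in $a$ of a function of regular segments when the parameters of the two endpoints are held fixed. Let $\rho$ be the density of $\mu$ in these parameters. If a Lipschitz function $\varphi$ of the segment and of $a$ is supported in a compact set of regular segments, then
\begin{equation}\label{eq:diff}
\Big(\int\varphi\,d\mu\Big)'=\int\rho^{-1}D(\rho\varphi)\,d\mu .
\end{equation}
Indeed, a partition of unity reduces this to differentiation under the integral in one chart. This formula only needs (\textbf{P}$_0$).

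With the normals as parameters, \eqref{eq:density} and \eqref{eq:telescope} give
\[
\rho=\tilde\rho\prod_{k=0}^Nc_k,\qquad
\tilde\rho=\frac{\prod_{k=0}^N\det\varrho_k}{2^{(d-1)(N-1)}\,m_{1,N-1}\prod_{k=0}^{N-1}\tau_k^{d-1}} .
\]
A \emph{passage} is a pair formed by a flight and a scatterer containing neither of its ends. Its \emph{clearance} $g$ is the distance between them. When $g$ is small it is the distance from the line of the flight to the scatterer, a smooth function of the two ends and of $a$ with bounded derivatives.

\begin{lemma}\label{lem:D}
For $j=1,2$, the derivatives $D^jn_k$, $D^jc_k$, $D^j\tau_k$ and $D^jg$ are uniformly bounded, the last for small $g$. Moreover $|D^j\log\tilde\rho|\le CN$ and $|D^jF_N|\le C\theta^N$.
\end{lemma}

\begin{proof}
Differentiating $\Phi=0$ gives $Dn=-G\,\partial_a\Phi$, which is bounded in $\ell^\infty$ by Lemma~\ref{lem:green}. Hence $DM$ is bounded. Then $DG=-G(DM)G$ also decays exponentially away from the diagonal, so $D^2n$ and $D^2M$ are bounded and $D^2G$ decays exponentially. The bounds on $\log\tilde\rho$, and on $F_N$ for bounded $N$, follow from $D\log|\det M|=\operatorname{tr}(G\,DM)$. For large $N$ we differentiate \eqref{eq:jacobi}. Every resulting term contains $G_{1r}$ or one of its derivatives.
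\end{proof}

\subsection{Convergence of the derivatives}\label{subsec:conv}
Fix a smooth nondecreasing function $\chi$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For small $\eta>0$ let
\[
U=\prod_{k=0}^N\chi(c_k/\eta)\prod_{k=0}^{N-1}\chi\big(1/(\eta\tau_k)\big),\qquad
V=\prod_{\text{passages}}\chi(g/\eta),\qquad
I_{N,\eta}=\int F_NUV\,d\mu .
\]
The integrand is smooth and supported in a compact set of regular segments, and $I_{N,\eta}\to I_N$ as $\eta\to0$. By \eqref{eq:diff},
\begin{equation}\label{eq:split}
I_{N,\eta}'=\int V\rho^{-1}D(\rho F_NU)\,d\mu+\int F_NU\,DV\,d\mu .
\end{equation}

To study the second integral we use coordinates adapted to a passage. The lines that pass close to a given scatterer are parametrized by their clearance $g$ and by a pair $u=(n,v)$ of orthogonal unit vectors: the line has direction $v$ and contains $X_a(n)+gn$. On flights, $\mu$ is the invariant measure of oriented lines. So $d\mu=\omega\,du\,dg$ with $\omega$ smooth in $(u,g,a)$. The second integral in \eqref{eq:split} is therefore a sum, over the $N$ flights and the finitely many walls, of terms
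\begin{equation}\label{eq:face}
\int_1^2\chi'(y)\int F_N\,(Dg)\,W\,\omega\,du\,dy\qquad(g=\eta y).
\end{equation}
Here $W$ is the product of all the cutoffs except that of the chosen passage.

\begin{lemma}\label{lem:null}
For every table and almost every $u$, the orbit of the tangent line $(u,0)$ has finite flights and no other tangency.
\end{lemma}

\begin{proof}
Suppose that the orbit of $u$ is tangent at time $0$ and has its next tangency at time $t$. The signed clearance $\tilde g$ at that place is smooth near $u$. Jacobi fields with $w(0)=0$ are tangent to $\{g=0\}$. Since $J(0,t)$ is invertible, one of them has $d\tilde g\neq0$. So these $u$ lie in countably many hypersurfaces, and the past is treated alike.

Infinite flights can occur only if $d=2$, and then only in rational directions. A nonzero Jacobi field with $w(0)=0$ has nonzero slope on every flight, so these directions correspond to countably many $u$.
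\end{proof}

\begin{proposition}\label{prop:C1}
Each $I_N$ is $C^1$, and $|I_N'|\le C\theta^N$.
\end{proposition}

\begin{proof}
We let $\eta\to0$ and $a\to a_0$ simultaneously, and show that \eqref{eq:split} has a limit of size $O(\theta^N)$. This implies that $I_{N,\eta}'$ converges uniformly to a continuous function, which proves the proposition. Suppose first that $N\ge2$, or that (\textbf{P}$_2$) holds.

Put $\psi(c)=c\chi(c/\eta)$, so that $|\psi'|\le C$. Then $\rho F_NU$ is the product of $\tilde\rho F_N\prod_k\psi(c_k)$ and the cutoffs in the $\tau_k$, each of which has derivative $O(\eta)$. By Leibniz' rule and Lemma~\ref{lem:D}, the first integrand in \eqref{eq:split} is the sum of a term bounded by $C\theta^N$ and of $N+1$ terms bounded by $C\theta^N/c_k$. In the $k$th of these we use the $k$th collision as variable of integration. As $d\mu/c=dx\,dv$ is a finite measure, the integrands are dominated. They converge at each segment that is regular for $a_0$, hence almost everywhere.

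The integrand in \eqref{eq:face} is bounded by $C\theta^N$, and it converges for almost every $u$ by Lemma~\ref{lem:null}. Thus the limit exists, is $O(\theta^N)$, and equals
\begin{equation}\label{eq:derivative}
I_N'=\int\big(DF_N+F_N\,D\log\rho\big)\,d\mu+\sum_{\text{flights}}\ \sum_{\text{walls}}\ \int_{g=0}F_N\,(Dg)\,\omega\,du .
\end{equation}

It remains to consider $N=1$ in the plane with infinite horizon, where $F_1=\log\tau_0$ is unbounded. By Dirichlet's approximation theorem, a segment of length $t$ that avoids a lattice of discs has its direction within $C/t$ of a fixed finite set. So $\{\tau_0>t\}$ has measure $O(1/t)$, both for $dx\,dv$ at either end and for $du$. The integrands are then uniformly integrable, and the same argument applies.
\end{proof}

This completes the proof of Theorem~\ref{th:A}.

\section{Lipschitz continuity of the derivative}\label{sec:C11}

Let now $d=2$ and assume (\textbf{P}$_2$), so that the cutoffs in the $\tau_k$ equal $1$. We shall differentiate \eqref{eq:split} once more. In \eqref{eq:face} the ends of the segment can no longer be held fixed, and we pay for this with the full expansion $J_{0N}$. In the plane $F_N$ is small enough to make up for it.

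\subsection{Auxiliary results}
Here $b_k=c_k\varrho_k/2=1/\K_k$, and for suitable orientations
\begin{equation}\label{eq:Mplane}
M_{kk}=1+b_k(\tau_{k-1}^{-1}+\tau_k^{-1}),\qquad M_{k,k+1}=-b_{k+1}/\tau_k,\qquad M_{k+1,k}=-b_k/\tau_k .
\end{equation}
The numbers $J(s,t)$ grow when the interval $[s,t]$ is enlarged. If a collision $i$ takes place between the times $s$ and $t$, then
\begin{equation}\label{eq:super}
J(s,t)\ge\K_i\,J(s,i)\,J(i,t).
\end{equation}
Also $J_{jk}\ge C^{-1}\theta^{-(k-j)}$, because $\tau_iB_i\ge\tau_i\K_i\ge C^{-1}$.

\begin{lemma}\label{lem:F}
As a function of the $b_k$ and the $\tau_k$,
\[
|F_N|+\Big|\frac{\partial F_N}{\partial\tau_k}\Big|+b_k\Big|\frac{\partial F_N}{\partial b_k}\Big|\le\frac{C\theta^N}{J_{0N}} .
\]
Only the $b_k$ with $0<k<N$ enter $F_N$.
\end{lemma}

\begin{proof}
The case $N=1$ is trivial. For $N=2$ we have $F_2=\log(1+b_1(\tau_0^{-1}+\tau_1^{-1}))$ and $J_{02}\le C/b_1$. For $N\ge3$, the Desnanot--Jacobi identity and \eqref{eq:telescope} give $F_N=\log(1-\varepsilon)$ with
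\[
\varepsilon=\frac{\prod_{k=1}^{N-2}b_kb_{k+1}\tau_k^{-2}}{m_{1,N-2}\,m_{2,N-1}}
=\frac{\tau_0\tau_{N-1}}{J_{0,N-1}J_{1N}}
=\frac{(1-\varepsilon)\,\tau_0\tau_{N-1}}{J_{0N}J_{1,N-1}}\le\frac{C\theta^N}{J_{0N}} .
\]
By Proposition~\ref{prop:series}, $1-\varepsilon$ is bounded below. By Lemma~\ref{lem:green}, the logarithms of the minors have bounded partial derivatives. The first expression for $\varepsilon$ now gives the derivative bounds.
\end{proof}

A \emph{fan} is a family of rays, parametrized by the angle $u$, that either issue from one point of $\partial Q$ or pass at a fixed small distance $g\ge0$ from one scatterer. We follow these rays forwards or backwards.

\begin{lemma}\label{lem:growth}
For every fan, every $k$ and every $\eta>0$:
\begin{enumerate}
\item the set of $u$ whose $k$th flight has a passage with clearance below $\eta$, other than the passage defining the fan, has measure at most $C\eta$;
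\item the set of $u$ whose $k$th collision, $k\ge1$, has $c_k<\eta$ has measure at most $C\eta^2$. In particular $\int du/c_k\le C$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the growth lemma for planar dispersing billiards with finite horizon \cite[Chapters 5 and 7]{CM}. Consider a measure of bounded mass carried by homogeneous unstable curves $\gamma$ with regular densities, and let $Z=\sum_\gamma\operatorname{mass}(\gamma)/|\gamma|$. The growth lemma says that all its forward images are measures of the same kind, with $Z$ bounded by $C(Z+1)$. The constant is uniform on compact families of tables \cite{CD,DZ,SYZ}.

After its first collision, a fan is carried by a bounded number of unstable curves of bounded curvature, with density comparable to $c$. Cutting them along the homogeneity strips $(j+1)^{-2}<c<j^{-2}$ gives $Z\le C\sum j^{-2}$. So $Z\le C$ at all later times.

Let $\tilde g$ be the signed distance from a scatterer to the flight leaving a point of one of these curves $\gamma$. Where $\tilde g$ is small, its derivative along $\gamma$ is bounded away from zero, since the rays diverge and have travelled a definite distance. Thus $\{|\tilde g|<\eta\}$ has length at most $C\eta$ in $\gamma$, and total mass at most $CZ\eta$. The same derivative bound deals with the initial flight. This proves (1). It also proves (2), because a collision with $c<\eta$ means that $-C\eta^2<\tilde g\le0$ on the preceding flight.
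\end{proof}

Fix a passage in a segment, with coordinates $(u,g)$, and let $\partial$ be the derivative in $a$ with $(u,g)$ held fixed.

\begin{lemma}\label{lem:partial}
For the collisions of the segment, and for the small clearances $\tilde g$ of its other passages,
\[
|\partial n_k|+|\partial c_k|\le\frac{CNJ_{0N}}{c_k}\qand|\partial\tilde g|\le CNJ_{0N}.
\]
If $0<k<N$, then $|\partial n_k|+|\partial c_k|\le CNJ_{0N}$.
\end{lemma}

\begin{proof}
By symmetry we consider only the future of the passage, which we place at time $0$. The variation of the ray starts with $w=O(1)$ and slope zero. It obeys the Jacobi equation, except that the motion of the wall at collision $i$ adds $O(1)$ to $w$ and $O(1/c_i)$ to its slope.

Let $t$ be the time of a later collision or close passage. It is at a definite distance from collision $i$. So the contribution of that collision to $w$ and to its slope, just before time $t$, is $O(J(i,t)/c_i)$. By \eqref{eq:super} this is $O(J(0,t))$. Summing over $i$, both quantities are $O(NJ(0,t))$.

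The derivative $\partial\tilde g$ is $O(|w|+1)$. The derivatives $\partial n_k$ and $\partial c_k$ are $O(NJ(0,t)/c_k)$, where $t$ is the time of collision $k$. Finally $J(0,t)\le J_{0N}$, and for $0<k<N$ inequality \eqref{eq:super} gives $J(0,t)/c_k\le CJ_{0N}$.
\end{proof}

\subsection{Bounds on the second derivatives}

\begin{proposition}\label{prop:C11}
We have $|I_{N,\eta}''|\le C\theta^N$, uniformly in $\eta$.
\end{proposition}

\begin{proof}
By \eqref{eq:diff}, the derivative of the first integral in \eqref{eq:split} is
\[
\int V\rho^{-1}D^2(\rho F_NU)\,d\mu+\int DV\,\rho^{-1}D(\rho F_NU)\,d\mu .
\]
Since $|\psi''|\le C\eta^{-1}\I_{[\eta,2\eta]}$, Lemma~\ref{lem:D} bounds the first integrand by
\[
C\theta^N\Big(\sum_{j\le k-1}\frac1{c_jc_k}+\sum_k\frac1{c_k}+\sum_k\frac{\I_{\{c_k<2\eta\}}}{\eta^2}\Big).
\]
Each summand has bounded integral. For the first kind, use collision $j$ as variable and apply Lemma~\ref{lem:growth}(2) to the fans from $x_j$. The second integral is a sum of terms like \eqref{eq:face}, with integrands bounded by $C\theta^N\sum_k1/c_k$. Lemma~\ref{lem:growth}(2) bounds it too.

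We are left with the derivative of \eqref{eq:face}, which we compute with $(u,y)$ fixed. Lemmas~\ref{lem:F} and~\ref{lem:partial} give
\[
|\partial F_N|\le C\theta^N\sum_k\frac1{c_k}.
\]
Here we used the last assertion of Lemma~\ref{lem:partial} to estimate $\partial b_k/b_k$. The factor $Dg$ is bounded. It is expressed through $G\,\partial_a\Phi$, so $|\partial(Dg)|\le C(1+\max_k|\partial n_k|)$. The same two lemmas then yield
\[
|F_N\,\partial(Dg)|\le C\theta^N\sum_k\frac1{c_k}
\qand
|F_N\,\partial W|\le C\theta^N\Big(\sum_k\frac{\I_{\{c_k<2\eta\}}}{\eta^2}+\sum_{\tilde g}\frac{\I_{\{\tilde g<2\eta\}}}{\eta}\Big).
\]
Also $\partial\omega$ is bounded. By Lemma~\ref{lem:growth}, all these terms have integral $O(\theta^N)$ with respect to $u$.
\end{proof}

Letting $\eta\to0$, the derivative of $I_N$ is Lipschitz with constant $C\theta^N$. Summing over $N$ proves Theorem~\ref{th:B}(1).

\section{Failure of second differentiability}\label{sec:sharp}

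We still assume $d=2$ and (\textbf{P}$_2$), and we let orbits go straight through tangencies. A \emph{triple} is a piece of orbit that begins and ends at tangencies and has exactly one more. We shall see that triples are the only source of jumps in the second derivative. To rule out cancellations, we first find a table that has only one.

\subsection{A table with a single triple}

\begin{lemma}\label{lem:single}
There is a table satisfying \textup{(\textbf{P}$_1$)} and \textup{(\textbf{P}$_2$)} that has exactly one triple, up to reversal and lattice translations. This triple is a straight segment, tangent at consecutive points $p_1,p_2,p_3$ to scatterers $S_1,S_2,S_3$ that are distinct on the torus.
\end{lemma}

\begin{proof}
Take a table with finite horizon and add three small discs tangent to a short free segment. Pass to a finite cover of the torus, so large that no free segment touches two lifts of the same scatterer, and single out one copy of the three discs.

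We describe nearby tables by the support functions $\sigma$ of their scatterers, with the $C^\infty$ topology. Thus $X(n)=\sigma n+\sigma'n^\perp$ and $\varrho=\sigma+\sigma''$. Let $\Gamma_0$ be the signed distance from $S_2$ to the relevant common tangent of $S_1$ and $S_3$. The differential $d\Gamma_0(\dot\sigma)$ is a linear combination, with nonzero coefficients, of the values of $\dot\sigma$ at $p_1,p_2,p_3$. So $\Sigma=\{\Gamma_0=0\}$ is a hypersurface, and a Baire space.

Consider any other triple of a table in $\Sigma$. Since $J(s,t)\neq0$, the orbit tangent at its two ends has a smooth continuation to nearby tables, if we ignore obstructions. Let $\Gamma$ be its signed clearance at the place of the middle tangency $q$. Countably many such locally defined functions account for all the other triples. It suffices to show that none of them vanishes on an open subset of $\Sigma$.

Suppose that one does. Then $d\Gamma$ vanishes on $\ker d\Gamma_0$ throughout that subset. Change $\sigma''$ at the reflection points of the triple, keeping $\sigma$ and $\sigma'$ fixed at those points, at its tangencies and at the $p_i$. The orbit and $d\Gamma_0$ do not change, and we stay in $\Sigma$. By \eqref{eq:Mplane}, $d\Gamma$ is a rational function of the radii $\varrho$ at the reflection points, and it is regular where all these radii are zero. Its value $\ell$ there must also vanish on $\ker d\Gamma_0$.

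When the radii are zero, each reflection point moves by $\dot\sigma n+\dot\sigma'n^\perp$, whatever the variation of the normals. Let $x^-$ and $x^+$ be the nearest reflection points or end tangencies before and after $q$, and let $\nu$ be the normal at $q$. Then
\[
\ell(\dot\sigma)=-\dot\sigma(q)+\sum_\pm\lambda^\pm\big\langle(\dot\sigma n+\dot\sigma'n^\perp)(x^\pm),\nu\big\rangle,\qquad\lambda^\pm>0 .
\]
The three points lie on different scatterers of the torus. So $\ell$ is a nonzero multiple of $d\Gamma_0$. At a transversal reflection $\langle n^\perp,\nu\rangle\neq0$, whereas $d\Gamma_0$ involves no derivative of $\dot\sigma$. Hence both $x^\pm$ are tangencies, and then $\{x^-,q,x^+\}=\{p_1,p_2,p_3\}$. This contradicts the choice of the triple.
\end{proof}

Let $Q_0$ be this table. Define $Q_a$ by subtracting $a$ from the support function of $S_2$. Lines close to the triple are parametrized by their signed distances $g_1,g_3$ to $S_1,S_3$. Their signed distance to $S_2$ is
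\[
g_2=a+\alpha g_1+\beta g_3+O(g_1^2+g_3^2),\qquad\alpha\beta\neq0 .
\]
The density of $\mu$ in these coordinates is $1/|p_1-p_3|$ at the origin.

The full orbit of the triple has no further tangency, since that would produce another triple. For $e=(e_1,e_3)\in\{0,1\}^2$, let $\mathcal O_e$ be this orbit with $p_i$ counted as a grazing collision if $e_i=1$ and as a passage if $e_i=0$. The point $p_2$ is always counted as a passage. Define
\[
\Delta_N=\sum_e(-1)^{e_1+e_3}\sum F_N ,
\]
where the inner sum runs over the $N$-segments of $\mathcal O_e$ that contain the flight through $p_2$. By \eqref{eq:Mplane}, the functions $F_N$ extend smoothly to grazing collisions, and their bounds persist by continuity.

\subsection{Local contributions}
For a function $K$ of $a$ we write $[K]=K''(0^+)-K''(0^-)$.

\begin{lemma}\label{lem:model}
Let $E(s_1,s_3)$ be smooth, with $E(0)=0$ and with nonzero partial derivatives $\alpha',\beta'$ at $0$. Let $f$ be a smooth function of $(a,\sqrt{s_1},\sqrt{s_3})$ supported near the origin. Then
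\[
K(a)=\int_{s_1>0,\ s_3>0,\ a+E>0}f\,ds
\]
is $C^1$, it is $C^2$ up to $0$ from each side, and $[K]=f(0)/(\alpha'\beta')$.
\end{lemma}

\begin{proof}
Solve $a+E=0$ as $s_3=\phi(a,s_1)$. Then $K'$ is the sum of the integral of $\partial_af$, which is $C^1$ in $a$, and of
\[
\int_{s_1>0,\ \phi>0}\frac{f}{|\partial_3E|}(a,s_1,\phi)\,ds_1 .
\]
The derivative of this integrand in $a$ is $O(\phi^{-1/2})$. Since $\partial\phi/\partial s_1\neq0$, it is uniformly integrable, and its integral is continuous in $a$. There remains the endpoint $s_1=-a/\alpha'+O(a^2)$, where $\phi=0$. It lies in the range of integration only when $a/\alpha'<0$, and it then contributes $-f(0)/(|\alpha'|\beta')+o(1)$ to $K''$.
\end{proof}

\begin{lemma}\label{lem:jump}
The function $I_N$ is $C^2$ up to $0$ from each side, and $[I_N]=2\Delta_N/(\alpha\beta\,|p_1-p_3|)$.
\end{lemma}

\begin{proof}
For each sequence of scatterers, consider the solutions of $\Phi=0$ at $a=0$ whose cosines and signed clearances are all nonnegative. They form a compact set. On it, $M$ is invertible by \eqref{eq:Mplane}, being diagonally dominant by columns. So the nearby solutions form a surface depending smoothly on $a$, to which $F_N$ and $\rho$ extend smoothly. The regular segments are those where the cosines and clearances are positive. By a partition of unity it is enough to work near one solution. We call a constraint \emph{active} if it vanishes there.

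\smallskip\noindent\emph{At most two active constraints.} Their differentials on the surface are independent. Indeed, at a passage the differential is $\pm w$. At a grazing collision $w=0$, and the differential of $c_k$ can be prescribed freely through $\xi_k$. Between two tangencies there is a Jacobi field with any given values of $w$ at both ends, and it extends beyond them. So the active constraints can be taken as coordinates, and the contribution is $C^\infty$ in $a$.

\smallskip\noindent\emph{Three active constraints.} They must come from $p_1,p_2,p_3$, and there can be no fourth. Suppose first that $p_2$ is a passage. Then the segment belongs to some $\mathcal O_e$ or to its reversal. We parametrize nearby segments by the line of the flight near $p_2$, and set $s_i=(-1)^{e_i}g_i$. They depend smoothly on $(a,\sqrt{s_1},\sqrt{s_3})$, and they are regular when $s_1,s_3,g_2>0$. By Lemma~\ref{lem:model}, the jump is
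\[
\frac{(-1)^{e_1+e_3}F_N}{\alpha\beta\,|p_1-p_3|}.
\]
Reversed segments give the same value, which accounts for the factor $2$.

Suppose now that $p_2$ is a collision. We use as coordinates the signed distance $g_1$ of the incoming line to $S_1$ and the signed distance $g_3$ of the outgoing line to $S_3$. To first order, the cosine at $p_2$ is a negative multiple of $a+\alpha g_1+\beta g_3$. Lemma~\ref{lem:model} applies again, with $a$ replaced by $-a$. This time $f(0)=0$, because the density of $\mu$ contains that cosine as a factor. So there is no jump.
\end{proof}

\subsection{The total jump}

\begin{proposition}\label{prop:total}
We have $\sum_N\Delta_N<0$.
\end{proposition}

\begin{proof}
Let $x^-$ and $x^+$ be reflection points far in the past and in the future of the triple. Apply \eqref{eq:telescope} to the part of $\mathcal O_e$ between them, and take the alternating sum over $e$.

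A subsegment that does not contain the flight through $p_2$ lies entirely before or after it. So these subsegments contribute a function of $e_1$ plus a function of $e_3$, which cancels. As $x^\pm$ recede, the right side of \eqref{eq:telescope} therefore tends to $\sum_N\Delta_N$.

For the left side, let $J$ refer to the orbit with all tangencies ignored. Since $b\K=1$, a grazing collision at $p$ between $s$ and $t$ replaces $J(s,t)$ by $J(s,p)J(p,t)$ in the product $J\prod b_k$. The alternating sum is then
\[
\log\frac{J(x^-,x^+)\,J(p_1,p_3)}{J(x^-,p_3)\,J(p_1,x^+)}
=\log\Big(1-\frac{J(x^-,p_1)}{J(x^-,p_3)}\cdot\frac{J(p_3,x^+)}{J(p_1,x^+)}\Big),
\]
by the Pl\"ucker relation for solutions of a second order linear equation. The fronts issued from $x^\pm$ reach $p_1$ and $p_3$ with bounded curvature, so both quotients are bounded below. The limit is thus negative.
\end{proof}

By Proposition~\ref{prop:C11}, $|I_N(a)-I_N(0)-aI_N'(0)|\le C\theta^Na^2$. So we may add up the one-sided expansions given by Lemma~\ref{lem:jump}:
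\[
\H(a)=\H(0)+a\H'(0)+\kappa a^2+\frac{\sum_N\Delta_N}{\alpha\beta\,|p_1-p_3|}\,\max(a,0)^2+o(a^2),
\]
for some constant $\kappa$. Together with Proposition~\ref{prop:total} and \eqref{eq:H}, this proves Theorem~\ref{th:B}(2).

\section{Semi-dispersing billiards}\label{sec:semi}

We now assume only (\textbf{P}$_0$), and prove Theorem~\ref{th:C}. The volume $|Q_a|$ is Lipschitz, so it suffices to consider $\H$. Lemma~\ref{lem:green} is no longer available, but convexity gives polynomial bounds in its place.

For a flight, let $g$ now denote the minimum of its length and of the clearances of its passages. This is a Lipschitz function of its ends and of $a$.

\begin{lemma}\label{lem:rare}
For $0<\eta<1$, the set where $c<\eta$, $g<\eta$ or $\tau>1/\eta$ has $\mu$-measure at most $C\eta$.
\end{lemma}

\begin{proof}
The claim for $c$ is clear, and that for $\tau$ follows from $\int\tau\,d\mu\le|S^{d-1}||Q|$. By transversality, the points of $\partial Q$ within $\eta$ of a second scatterer have measure $O(\eta)$. Any flight with $g<\eta$ and with neither end in this set crosses the $\eta$-neighborhood of a scatterer without touching the scatterer. By Crofton's formula, the measure of such lines on the torus is proportional to the difference between the areas of the two boundaries, which is $O(\eta)$.
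\end{proof}

In particular $\log\tau$ and $\log c$ are bounded in $L^2(\mu)$. As $0\le B_k\le\tau_{k-1}^{-1}+C/c_k$, it follows that
\begin{equation}\label{eq:L2}
\|\log\det J_{0N}\|_{L^2(\mu)}\le CN .
\end{equation}

\begin{lemma}\label{lem:approx}
For $N\ge2$ we have $|\H-\H_N/N|\le C(\log N)/N$.
\end{lemma}

\begin{proof}
Let $t_k=\tau_0+\dots+\tau_{k-1}$. We use Sinai's estimate $0\le B_k-B\le1/t_k$. It follows by induction from \eqref{eq:B}, since the map $B\mapsto B(I+\tau B)^{-1}$ is monotone and turns a gap $1/t$ into a gap of at most $1/(t+\tau)$. Hence
\[
0\le\int\log\det(I+\tau_kB_k)\,d\mu-\H\le(d-1)\int\log\frac{t_{k+1}}{t_k}\,d\mu .
\]
Sum over $0<k<N$. The right side telescopes, and $\int\log t_N\,d\mu\le C\log N$ by Jensen's inequality.
\end{proof}

Define
\[
\H_{N,\eta}=\int\log\det J_{0N}\ \prod_{k=0}^N\chi(c_k/\eta)\prod_{k=0}^{N-1}\chi(g_k/\eta)\,\chi\big(1/(\eta\tau_k)\big)\,d\mu ,
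\]
where $g_k$ refers to the $k$th flight. Lemma~\ref{lem:rare} and \eqref{eq:L2} give
\begin{equation}\label{eq:cut}
|\H_N-\H_{N,\eta}|\le CN(N\eta)^{1/2}.
\end{equation}

\begin{lemma}\label{lem:poly}
There is an absolute constant $m$ such that $|\H_{N,\eta}'|\le C(N/\eta)^m$.
\end{lemma}

\begin{proof}
On the support of the cutoffs, $c_k\ge\eta$ and $\eta\le\tau_k\le1/\eta$. Orbit segments are critical points of the length of the polygon $x_0\dots x_N$ with fixed ends. The Hessian $\mathcal L$ of the length takes the value $\langle Lw,w\rangle$ on a variation $(\dot x_k)$, where $w_k=\pi_k\dot x_k$. By convexity of the scatterers,
\[
\langle Lw,w\rangle\ge\eta\sum_k|w_{k+1}-w_k|^2\ge\frac{\eta}{N^2}\sum_k|w_k|^2\ge\frac{\eta^3}{N^2}\sum_k|\dot x_k|^2 .
\]
The derivatives of order at most three of each $\tau_k$ are $O(\eta^{-2})$. Therefore $Dx_k$, $Dc_k$, $D\log\tau_k$, $Dg_k$ and $D\log\det\mathcal L=\operatorname{tr}(\mathcal L^{-1}D\mathcal L)$ are all bounded by $C$ times a fixed power of $N/\eta$. The dimension enters only in $C$.

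In orthonormal frames, $\det\mathcal L=\det L\prod_{0<k<N}c_k^2$. By \eqref{eq:detJ} and \eqref{eq:density}, bounds of the same form hold for $\log\det J_{0N}$, $D\log\det J_{0N}$ and $D\log\rho$. The lemma follows from \eqref{eq:diff}.
\end{proof}

Take $\eta=N^{-3}$. Lemma~\ref{lem:approx}, \eqref{eq:cut} and Lemma~\ref{lem:poly} give
\[
|\H(a)-\H(\tilde a)|\le C\,\frac{\log N}{N}+CN^{4m}|a-\tilde a|\qquad\text{for all }N\ge2 .
\]
Choosing $N$ close to $|a-\tilde a|^{-1/(4m+1)}$ proves Theorem~\ref{th:C}, with $\gamma=1/(4m+2)$.

\begin{thebibliography}{DMS}

\bibitem[AS]{AS} A. Al Dowais, L. Stoyanov, \emph{Differentiability of the largest Lyapunov exponent for planar open billiards}, Mathematics 11 (2023).

\bibitem[ACF]{ACF} J. F. Alves, M. Carvalho, J. M. Freitas, \emph{Statistical stability and continuity of SRB entropy for systems with Gibbs-Markov structures}, Comm. Math. Phys. 296 (2010); arXiv:0905.1165.

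\bibitem[AOT]{AOT} J. F. Alves, K. Oliveira, A. Tahzibi, \emph{On the continuity of the SRB entropy for endomorphisms}, J. Stat. Phys. 123 (2006).

\bibitem[AV]{AV} J. F. Alves, M. Viana, \emph{Statistical stability for robust classes of maps with non-uniform expansion}, Ergodic Theory Dynam. Systems 22 (2002).

\bibitem[BG]{BG} W. Bahsoun, S. Galatolo, \emph{Linear response due to singularities}, Nonlinearity 37 (2024).

\bibitem[Ba]{Ba} V. Baladi, \emph{Linear response, or else}, Proceedings of the ICM, Seoul 2014; arXiv:1408.2937.

\bibitem[BBS]{BBS} V. Baladi, M. Benedicks, D. Schnellmann, \emph{Whitney--H\"older continuity of the SRB measure for transversal families of smooth unimodal maps}, Invent. Math. 201 (2015).

\bibitem[BT]{BT} P. B\'alint, I. P. T\'oth, \emph{Exponential decay of correlations in multi-dimensional dispersing billiards}, Ann. Henri Poincar\'e 9 (2008).

\bibitem[Ca]{Ca} G. Canestrari, \emph{Linear response for Sinai billiards with small holes}, arXiv:2604.19671.

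\bibitem[Ch91]{Ch91} N. Chernov, \emph{A new proof of Sinai's formula for the entropy of hyperbolic billiard systems}, Funct. Anal. Appl. 25 (1991).

\bibitem[Ch00]{Ch00} N. Chernov, \emph{Entropy values and entropy bounds}, in: Hard Ball Systems and the Lorentz Gas, Springer, 2000.

\bibitem[CD]{CD} N. Chernov, D. Dolgopyat, \emph{Brownian Brownian motion I}, Mem. Amer. Math. Soc. 198 (2009).

\bibitem[CM]{CM} N. Chernov, R. Markarian, \emph{Chaotic Billiards}, Amer. Math. Soc., 2006.

\bibitem[Co]{Co} G. Contreras, \emph{Regularity of topological and metric entropy of hyperbolic flows}, Math. Z. 210 (1992).

\bibitem[DZ]{DZ} M. Demers, H.-K. Zhang, \emph{A functional analytic approach to perturbations of the Lorentz gas}, Comm. Math. Phys. 324 (2013).

\bibitem[DMS]{DMS} S. Demko, W. Moss, P. Smith, \emph{Decay rates for inverses of band matrices}, Math. Comp. 43 (1984).

\bibitem[KS]{KS} A. Katok, J.-M. Strelcyn, \emph{Invariant Manifolds, Entropy and Billiards; Smooth Maps with Singularities}, Lecture Notes in Math. 1222, Springer, 1986.

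\bibitem[MM]{MM} R. MacKay, J. Meiss, \emph{Linear stability of periodic orbits in Lagrangian systems}, Phys. Lett. A 98 (1983).

\bibitem[PS]{PS} V. Petkov, L. Stoyanov, \emph{Geometry of Reflecting Rays and Inverse Spectral Problems}, Wiley, 1992.

\bibitem[Ru]{Ru} D. Ruelle, \emph{Differentiation of SRB states}, Comm. Math. Phys. 187 (1997).

\bibitem[SVV]{SVV} R. Saghin, P. Valenzuela-Henr\'{\i}quez, C. V\'asquez, \emph{Regularity with respect to the parameter of Lyapunov exponents for diffeomorphisms with dominated splitting}, Mem. Amer. Math. Soc. 300 (2024).

\bibitem[Si70]{Si70} Ya. G. Sinai, \emph{Dynamical systems with elastic reflections}, Russian Math. Surveys 25 (1970).

\bibitem[Si79]{Si79} Ya. G. Sinai, \emph{Development of Krylov's ideas}, in: N. S. Krylov, Works on the Foundations of Statistical Physics, Princeton Univ. Press, 1979.

\bibitem[SYZ]{SYZ} M. Stenlund, L.-S. Young, H.-K. Zhang, \emph{Dispersing billiards with moving scatterers}, Comm. Math. Phys. 322 (2013).

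\bibitem[Yo]{Yo} L.-S. Young, \emph{Statistical properties of dynamical systems with some hyperbolicity}, Ann. of Math. 147 (1998).

\end{thebibliography}

\end{document}
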